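\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{cl}}

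\title{A Tits alternative for bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated linear group over an arbitrary field either is virtually solvable or has infinite-dimensional, non-Hausdorff real bounded cohomology in every sufficiently large degree. In particular, a finitely generated linear group is boundedly acyclic only if it is amenable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group and let $H^n_b(\Gamma)$ be its bounded cohomology with trivial real coefficients. One says that $\Gamma$ is \emph{boundedly acyclic} if $H^n_b(\Gamma)=0$ for all $n\geq 1$. Amenable groups have this property, and Johnson \cite{Jo} showed that amenability is equivalent to the vanishing of bounded cohomology with coefficients in every dual Banach module.

Trivial coefficients do not suffice in general. Matsumoto--Morita \cite{MM} found the first non-amenable boundedly acyclic group. L\"oh \cite{Lo} gave countable examples, Fournier-Facio--L\"oh--Moraschini \cite{FLM} gave finitely presented ones, and Monod \cite{Mo2} proved that every wreath product $G\wr\mathbb Z$ is boundedly acyclic. These proofs rely on many commuting conjugates of a given subgroup, which a linear group cannot have unless the subgroup is abelian. Even so, Monod \cite{Mo3} showed that $\SL_d(K)$ is boundedly acyclic when $K$ is a global function field. This leaves the question of whether a non-amenable boundedly acyclic group can be both linear and finitely generated.

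The free subgroups provided by Tits \cite{Ti} do not settle the question, since bounded classes need not extend from subgroups. Two sources of non-zero classes are well understood. One is negative curvature. Brooks \cite{Br} constructed infinitely many classes of degree $2$ on free groups, Soma \cite{So} discovered that $H^3_b$ can fail to be Hausdorff, and Franceschini--Frigerio--Pozzetti--Sisto \cite{FFPS} extended this to all acylindrically hyperbolic groups. The other is the ambient group of a lattice, whose continuous bounded cohomology injects into that of the lattice. In higher rank it accounts for all classes in a range of low degrees, by Burger--Monod \cite{BuM} and Monod \cite{Mo1}. For a general linear group neither source is available. Such a group may be a subgroup of an $S$-arithmetic group, of unknown index and dense in every local factor.

In this article we answer the question in the negative, in every characteristic and in the following stronger form.

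\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finitely generated group which has a finite-dimensional representation, over some field, whose image is not virtually solvable. Then there exists $n_0$ such that, for every $n\geq n_0$, the classes of seminorm zero form an infinite-dimensional subspace of $H^n_b(\Gamma)$.
\end{theorem}

\begin{corollary}
For a finitely generated linear group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is virtually solvable;
\item $\Gamma$ is amenable;
\item $\Gamma$ is boundedly acyclic;
\item $H^n_b(\Gamma)$ is finite-dimensional for infinitely many $n$.
\end{enumerate}
\end{corollary}

The results of \cite{Mo1,Mo3} show that finite generation cannot be omitted and that $n_0$ must depend on $\Gamma$. We make no attempt to optimize $n_0$, and we prove nothing about classes of positive seminorm.

The proof starts from cocycles on binary words. They are sums of terms indexed by subwords, with a bound that does not depend on the length of the word, and they have no primitive of small norm. We realize the letters by elements of $\Gamma$ of rapidly increasing size and sum the resulting cochains over $\Gamma$. The difficulty is that in higher rank a single simplex can run alongside arbitrarily many translates of a given word. We therefore use all the places of a global field at once to modify each term, so that it vanishes unless the simplex determines the translate up to boundedly many choices. This modification is what requires the degree to be large.

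Section \ref{sec:words} constructs the cocycles on words. Section \ref{sec:linear} reduces the problem to a global field and proves the necessary facts on contracting sequences and on volumes, for archimedean and non-archimedean places together. In Section \ref{sec:cocycles} we define the cocycles on the group, bound them and evaluate them. The Appendix describes the construction on a tree, where it is elementary, and may be read first.

\section{Bounded cochains and words}\label{sec:words}

This section is purely combinatorial. The complex that we use is a one-directional version of the aligned chains of Bucher--Monod \cite{BM}.

\subsection{Set up}

We write $C^n_b(\Gamma)$ for the space of bounded $\Gamma$-invariant functions $\Gamma^{n+1}\to\R$, and $\dd$ for the homogeneous coboundary. Chains are finite real combinations of $\Gamma$-orbits of tuples, with the $\ell^1$-norm. A cochain on a set $X$ is any function $X^{n+1}\to\R$.

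Let $p$ be a map from the non-empty finite subsets of $X$ to a set $X'$, and let $z$ be an alternating $n$-cochain on $X'$. Barycentric subdivision gives a cochain on $X$,
\[
p^\sharp z(x_0,\dots,x_n)=\sum_{\pi}\sgn(\pi)\,z\bigl(p(\tau_0),\dots,p(\tau_n)\bigr),\qquad \tau_k=\{x_{\pi(0)},\dots,x_{\pi(k)}\},
\]
where $\pi$ runs over the permutations of $\{0,\dots,n\}$. The operator $p^\sharp$ commutes with $\dd$. If $X$ is totally ordered and $p(\tau)=g(\min\tau)$ for a map $g\colon X\to X'$, then $p^\sharp z=g^*z$. If $z$ is a cocycle and $q$ is a second map like $p$, the usual prism operator gives $q^\sharp z-p^\sharp z=\dd P$, where
\begin{equation}\label{eq:prism}
P(x_0,\dots,x_{n-1})=\sum_{\pi}\sgn(\pi)\sum_{k=0}^{n-1}(-1)^kz\bigl(p(\tau_0),\dots,p(\tau_k),q(\tau_k),\dots,q(\tau_{n-1})\bigr).
\end{equation}

A \emph{word} of length $m$ is an element $\bs=(s_1,\dots,s_m)\in\{\pm1\}^m$. Its \emph{positions} are the integers $0,\dots,m$, and the letter $s_j$ lies between $j-1$ and $j$. We write $[l,r]=\{l,\dots,r\}$, and $\cl_{l,r}$ for the nearest point map $\mathbb Z\to[l,r]$.

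\begin{definition}
A \emph{system} of degree $n$ and size $C$ on $[0,m]$ assigns to all $0\le l<r\le m$ and every word $\bs$ an alternating $n$-cocycle $z_{l,r}(\bs;\cdot)$ on the set $[l,r]$, such that:
\begin{itemize}
\item $z_{l,r}(\bs;\cdot)$ depends only on $s_{l+1},\dots,s_r$;
\item it vanishes on a tuple unless both $l$ and $r$ occur in it;
\item for every $\bs$ and every $\bk\in\mathbb Z^{n+1}$,
\begin{equation}\label{eq:size}
\sum_{l<r}\bigl|z_{l,r}(\bs;\cl_{l,r}\bk)\bigr|\le C.
\end{equation}
\end{itemize}
We put $z(\bs;\bk)=\sum_{l<r}z_{l,r}(\bs;\cl_{l,r}\bk)$.
\end{definition}

A \emph{word chain} is a sum $c=\sum c_{\bk}[\bk]$ over increasing tuples $\bk=(k_0,\dots,k_n)$ of positions, whose coefficients are real functions of $\bs$. Its boundary is taken for each $\bs$ separately. With $\E$ denoting the average over all words, we define
\[
\langle z,c\rangle=\sum_{\bk}\E\bigl(c_{\bk}(\bs)z(\bs;\bk)\bigr),\qquad
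\|c\|=\sum_{\bk}\E\,\bigl|\E(c_{\bk}\mid s_{k_0+1},\dots,s_{k_n})\bigr|.
\]
A function $P(\bs;\bk)$ is \emph{local} if it depends on $\bs$ only through the letters between the smallest and the largest entry of $\bk$. In that case $|\langle P,c\rangle|\le\|c\|\sup|P|$.

\subsection{Raising the degree}

We start from a counting cocycle of Brooks type. The degree goes up by one when words are read along the branches of a tree.

\begin{proposition}\label{prop:words}
For every $n\geq2$ there is a constant $C_n$ with the following property. For every $T>0$ there exist $m$, a system of degree $n$ and size $C_n$ on $[0,m]$, and a word chain $c$ of degree $n$ such that $\langle z,c\rangle>T\|\partial c\|$.
\end{proposition}

\begin{proof}
\textit{Degree two:} For $0<i<m$ put $z_{i-1,i+1}(\bs;i-1,i,i+1)=s_is_{i+1}$, and let all other $z_{l,r}$ be zero. This system has size $1$. Let $f$ equal $2^{m-1}$ on the two constant words, $-2^{m-1}$ on the two alternating words, and $0$ elsewhere. For $c=f\sum_{i=1}^{m-1}[0,i,i+1]$ we have
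\[
\langle z,c\rangle=2(m-1),\qquad \partial c=f\sum_{i=0}^{m-1}[i,i+1]-f\,[0,m].
\]
Since $\E(f\mid s_i)=0$ for all $i$, we get $\|\partial c\|=2$.

\textit{The new system:} Suppose that $z$ and $c$ are given in degree $n$ on $[0,m]$. Take the rooted tree whose leaves have height $0$, whose root has height $m$, and in which every other vertex than a leaf has $b$ children. Write it as a string of $m'$ nested parentheses, so that a vertex $J$ opens at index $\alpha_J$ and closes at index $\beta_J$. We say that $J$ \emph{encloses} the positions $\alpha_J\le k<\beta_J$.

For a word $\bs'$ of length $m'$ put $t_J=s'_{\alpha_J}s'_{\beta_J}$. If $x$ is a leaf and $J_i(x)$ is its ancestor of height $i$, put
\[
\bs(x)=(t_{J_0(x)},\dots,t_{J_{m-1}(x)})\in\{\pm1\}^m.
\]

Let $J$ have height $r-1$, where $1\le r\le m$. Suppose that $v_0,\dots,v_{n-1}$ lie on the branch from a leaf $x$ to $J$, and have heights $i_0,\dots,i_{n-1}$. Put
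\[
\zeta_J(v_0,\dots,v_{n-1})=\sum_{l<r}z_{l,r}\bigl(\bs(x);\cl_{l,r}(i_0),\dots,\cl_{l,r}(i_{n-1}),r\bigr).
\]
The term of index $l$ vanishes unless some $i_k\le l$, so it does not depend on the choice of $x$. The cochain $\zeta_J$ is a cocycle on each branch, because $z_{l,r}$ vanishes on tuples that omit $r$.

Let $p$ send a set of positions enclosed by $J$ to the lowest vertex enclosing all of them. An increasing chain of sets is sent into a branch. Hence $p^\sharp\zeta_J$ is defined, and is an alternating $(n-1)$-cocycle on $[\alpha_J,\beta_J-1]$. Put
\[
z'_{\alpha_J-1,\beta_J}(\bs';\alpha_J-1,k_1,\dots,k_n,\beta_J)=p^\sharp\zeta_J(k_1,\dots,k_n),
\]
and extend by alternation and by zero. This is a cocycle of degree $n+1$, and it depends only on the letters of indices $\alpha_J,\dots,\beta_J$. Let all other $z'_{l,r}$ be zero.

For a given tuple, the vertices $J$ which contribute enclose its $n$ middle entries, so they have distinct heights. Applying \eqref{eq:size} to each of the $n!$ terms of the subdivision shows that $z'$ has size $C_{n+1}=n!\,C_n$.

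\textit{The new chain:} Write $\partial c=\sum a_{\bk}[\bk]$ and put
\[
c'=b^{-m}\sum_{x}\sum_{\bk}a_{\bk}(\bs(x))\,\bigl[0,\alpha_{J_{k_{n-1}}(x)},\dots,\alpha_{J_{k_0}(x)},m'\bigr],
\]
where $x$ runs over the leaves. Each $\bs(x)$ is uniformly distributed. Moreover $z_{l,r}(\bs;\cdot\,,r)$ is a primitive of $z_{l,r}(\bs;\cdot)$, up to a sign depending only on $n$. Therefore
\[
\langle z',c'\rangle=\pm\sum_{\bk}\sum_{l<r}\E\bigl(a_{\bk}(\bs)z_{l,r}(\bs;\cl_{l,r}\bk,r)\bigr)=\pm\langle z,c\rangle .
\]

Since $\partial\partial c=0$, only the faces omitting $0$ or $m'$ survive in $\partial c'$. Fix $\bk$, and vertices $v_0,\dots,v_{n-1}$ of heights $k_0,\dots,k_{n-1}$ on a branch. There are $b^{m-k_0}$ such choices. Up to sign, the two corresponding faces have as coefficient $b^{k_0-m}$ times the average of $a_{\bk}(\bs(x))$ over the leaves $x$ below $v_0$.

The subtrees of the children of $v_0$ carry independent letters. Hence this average differs from $\E(a_{\bk}\mid s_{k_0+1},\dots,s_m)$, evaluated along the branch, by at most $b^{-1/2}\sup|a_{\bk}|$ in $L^1$. Next, if $J$ is $v_{n-1}$ or one of its ancestors, then one of $s'_{\alpha_J},s'_{\beta_J}$ lies outside the face. The conditional expectation in the definition of the norm thus averages over all these $t_J$, that is, over the letters of $\bs(x)$ of index greater than $k_{n-1}$. It follows that
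\[
\|\partial c'\|\le 2\|\partial c\|+2b^{-1/2}\sum_{\bk}\sup|a_{\bk}|.
\]
We conclude by starting from $2T$ in degree $n$, taking $b$ large, and changing the sign of $c'$ if necessary.
\end{proof}

\section{Linear groups over global fields}\label{sec:linear}

Here we attach to $\Gamma$ a finite set of places and a finite set of representations. None of the objects in this section depends on the degree or on a system of cocycles.

\subsection{Set up}

Let $\Gamma$ be as in Theorem \ref{thm:main}. A finitely generated linear group which is not virtually solvable has a representation over a global field $K$ whose image is not virtually solvable \cite[\S3]{BG}. Fix such a representation of $\Gamma$. Let $\Lambda$ be the preimage of the identity component of the Zariski closure of the image. It is a normal subgroup of finite index, and it inherits an irreducible Zariski topology.

After a finite extension of $K$, the identity component has a split, adjoint, simple quotient $H$. We obtain a homomorphism
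\[
\rho\colon\Lambda\longrightarrow H(K)
\]
with Zariski dense image $\Delta$. Choose representatives $\gamma$ for $\Gamma/\Lambda$, including $1$, and put $\rho_\gamma(\lambda)=\rho(\gamma\lambda\gamma^{-1})$. We choose them so that each $\rho_\gamma$ either equals $\rho$ or is not conjugate to $\rho$ under $\Delta$. Let $\cR$ be the set of the $\rho_\gamma$. They all have image $\Delta$.

Let $W$ be a non-trivial simple $H$-module with highest weight vector $\eta$. Put $\xi=\eta\otimes\eta$, let $U\subseteq W\otimes W$ be the submodule generated by $\xi$, and let $e=\dim U$.

We call an $H$-module $M$ \emph{admissible} if its dual is generated by an eigenvector of non-zero weight for a Borel subgroup. Then $M$ has a simple non-trivial socle. The weights of $M$ lie in the convex hull of those of the socle, so every element has the same spectral radius on both. The module $W$ is admissible.

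\begin{lemma}\label{lem:covariants}
Let $0<k<e$, and let $X_k\subset\mathbb P(\bigwedge^kU)$ be the projective variety of $k$-dimensional subspaces which contain a translate of $\xi$. After a finite extension of $K$, there are finitely many homogeneous equivariant polynomial maps from $\bigwedge^kU$ to admissible modules which have no common zero on $X_k$.
\end{lemma}

\begin{proof}
Since $\xi$ generates $U$, the group $H$ has no fixed point on $X_k$. In characteristic zero we can therefore take the projections onto the non-trivial simple summands.

In general we work over $\bar K$. The closure of the orbit of any $x\in X_k$ contains the line of a lowest weight vector $y$, of weight $-\mu$ say, and $\mu\neq0$ because this line is not fixed by $H$. Let $y'$ be a highest weight vector in the simple module of highest weight $\mu$. The vector $y\otimes y'$ is fixed by a maximal torus, so its orbit is closed \cite[\S2.13]{St}. By geometric reductivity \cite{Ha}, invariant polynomials separate disjoint closed orbits. Thus $F(y\otimes y')\ne0$ for some homogeneous invariant $F$ of positive degree.

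The polynomial $F(\cdot\otimes y')$ is a Borel eigenvector of non-zero weight. Evaluation of its translates defines an equivariant map to an admissible module, and this map does not vanish at $x$. Finitely many such maps suffice, as $X_k$ is noetherian.
\end{proof}

Let $\cF$ be the set of these maps, for all $k$. Let $\Sigma$ be the set of places $v$ of $K$ at which $\Delta$ is unbounded. Since $\Delta$ is finitely generated, $\Sigma$ is finite and $\Delta$ is discrete in $\prod_{v\in\Sigma}H(K_v)$. In particular $\Sigma$ is not empty. We use repeatedly that a non-trivial representation of $H$ is a finite morphism, and so is proper on $K_v$-points.

A \emph{test} is a triple $\alpha=(\varrho,v,M)$, where $\varrho\in\cR$, $v\in\Sigma$, and $M$ is either $W$ or the target of a map in $\cF$. The group $\Lambda$ acts on $M_\alpha=M\otimes K_v$ through $\varrho$. We give all vector spaces over $K_v$ the supremum norm of a fixed basis. For $y\ne0$ and a subspace $V$ we write $\dist(y,V)=\inf_{y'\in V}\|y-y'\|/\|y\|$.

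\subsection{Contracting sequences}

The \emph{top space} of an automorphism is the sum of its generalized eigenspaces for the eigenvalues of maximal absolute value. The first step below is the familiar construction of simultaneously proximal elements (cf. \cite{Ti,AMS}).

\begin{lemma}\label{lem:a}
There exists $a\in\Lambda$ with the following properties. For a test $\alpha$, let $I_\alpha$ be the top space of $a$ in $M_\alpha$ and let $R_\alpha$ be its $a$-invariant complement.
\begin{enumerate}
\item[(i)] There is a linear form $\phi_\alpha$ vanishing on $R_\alpha$ whose translates span $M_\alpha^*$.
\item[(ii)] If $(\varrho,v,M)$ is a test, $u\in\Delta$ and $(\varrho,u)\ne(\rho,1)$, then for some $h\in\Lambda$
\[
u\rho(h)I_{\rho,v,M}\cap\varrho(h)I_{\varrho,v,M}=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ run over the non-trivial composition factors of the $M_\alpha$. Let $k_L$ be the least rank of a non-zero limit in $\operatorname{End}(L)$ of scalar multiples of elements of $\Delta$. As $\Delta$ is unbounded and has determinant $1$, we have $k_L<\dim L$.

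Consider the families $\pi=(\pi_L)$ of non-zero limits which come from a single sequence in $\Lambda$. Given two of them, $\pi'h\pi$ is a third one for all $h$ in a non-empty Zariski open subset of $\Lambda$. Hence some $\pi$ has rank $k_L$ for every $L$. Replacing it by a suitable $h\pi$ we get $\pi_L^2\neq0$. By minimality $\pi_L^2$ has rank $k_L$, so $\pi_L$ has exactly $k_L$ non-zero eigenvalues.

An element $a\in\Lambda$ whose rescalings are close to $\pi$ has top spaces of dimension at most $k_L$. A non-zero limit of rescaled powers of $a$ has its image in the top space. So this space has dimension $k_L$ and equals that image. In particular $a$ has spectral radius greater than $1$ on every $M_\alpha$.

For (i), take a form which vanishes on $R_\alpha$ but not on the socle. The common kernel of its translates is a submodule not containing the socle, and so is zero.

For (ii), let $a',a''\in\Delta$ have top spaces $I',I''\subset L$ of dimension $k_L$. We claim that $I'=I''$ or $I'\cap I''=0$. The ratios $\|gy\|/\|gy'\|$, for $g\in\Delta$ and unit vectors $y,y'\in I'$, are bounded, since otherwise we would obtain a non-zero limit of rank less than $k_L$. So all non-zero vectors of $I'$ have the same exponential growth rate under the negative powers of $a''$. The smallest possible rate is attained exactly on $I''$, which proves the claim.

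Now fix a non-trivial composition factor $L$ of $M\otimes K_v$, and let $I',I''$ be the top spaces of $\rho(a),\varrho(a)$ in $L$. Suppose that $u\rho(h)I'$ meets $\varrho(h)I''$ non-trivially for all $h$. Then the two spaces are always equal. Consequently, for $g\in\Lambda$, the element $u^{-1}\varrho(g)^{-1}u\rho(g)$ fixes every translate of $I'$. Since $H$ is simple and adjoint, this element is trivial. Thus $\varrho=u\rho u^{-1}$, which forces $\varrho=\rho$ and $u=1$.

We may therefore choose $h$ for which the intersection is zero in every such $L$. A non-zero vector in the intersection in (ii) would have non-zero image in some composition factor. That factor would be non-trivial, because the eigenvalues involved have absolute value greater than $1$, and the image would lie in both top spaces. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:contract}
There exist subspaces $I^s_\alpha\subsetneq M_\alpha$ and elements $b^s_N\in\Lambda$, for $s=\pm1$ and $N\geq1$, such that for all tests:
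\begin{enumerate}
\item[(a)] if $\dist(y,R_\alpha)\geq1/N$, then $\dist(b^s_Ny,I^s_\alpha)\le1/N$;
\item[(b)] $hI^s_\alpha\cap R_\alpha=0$ for all $h\in\Lambda$;
\item[(c)] $uI^s_{\rho,v,M}\cap I^{s'}_{\varrho,v,M}=0$ for $u\in\Delta$, unless $(\varrho,u,s')=(\rho,1,s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cL$ be the closure of the $\Lambda$-orbit of $I=(I_\alpha)$ in the product of the Grassmannians. Statements (b) and (c) are countably many open conditions on $(I^+,I^-)\in\cL\times\cL$. Each of them holds at some point of $\Lambda I\times\Lambda I$, by Lemma \ref{lem:a}.

Suppose that one of them fails on a neighbourhood of $(gI,g'I)$. Take $h,h'$ in the non-empty Zariski open subset of $\Lambda$ on which $hI_\alpha\cap R_\alpha=0$ for all $\alpha$. The condition then fails at $(ga^ihI,g'a^ih'I)$ for all large $i$. The Zariski closure of these powers of $a$ is a group, so it fails for $i=0$ as well. By Zariski density it fails on all of $\Lambda I\times\Lambda I$, which is absurd. Baire's theorem now gives $(I^+,I^-)$.

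Finally, take $b^s_N=ga^i$, choosing first $g$ with $gI$ close to $I^s$ and then $i$ large.
\end{proof}

\subsection{Volumes}

Fix $t_1,\dots,t_e\in\Delta$ such that the $t_i\xi$ form a basis of $U$. For a non-empty finite set $\tau\subset\Delta$ put $Y(\tau)=\{xt_i\xi\colon x\in\tau,\ 1\le i\le e\}$. For $u\in\Delta$ and $v\in\Sigma$ define
\[
\vol_v(S,u)=\frac{\|\bigwedge_{y\in S}u^{-1}y\|_v}{\prod_{y\in S}\|u^{-1}y\|_v},\qquad
\omega_{v,k}(\tau,u)=\max_{S\subseteq Y(\tau),\ |S|=k}\vol_v(S,u),
\]
and put $\lambda(\tau,u)=-\log\min_v\omega_{v,e}(\tau,u)$.

The next lemma is a metric relative of the finiteness of stable lattices for a configuration of hyperplanes, as in Keel--Tevelev \cite{KT}.

\begin{lemma}\label{lem:pin}
For every $\varepsilon>0$ there is a finite set $B(\varepsilon)\subset\Delta$ with the following property. Suppose that for each $v\in\Sigma$ there is a set $S_v\subset\Delta\xi$ of $e$ vectors with $\vol_v(S_v,u)\geq\varepsilon$ and $\vol_v(S_v,u')\geq\varepsilon$. Then $u^{-1}u'\in B(\varepsilon)$.
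\end{lemma}

\begin{proof}
It is enough to bound $u^{-1}u'$ at each place. By the Cartan decomposition we may assume that $u=1$ and that $u'$ lies in a fixed split maximal torus. Write $S_v=\{y\otimes y\colon y\in S\}$. Let $y_i$ be weight coordinates on $W$, on which $u'^{-1}$ acts by scalars of absolute value $\exp(\mu_i)$. For $0\le t\le1$ put
\[
\ell_y(t)=\max_i\,(t\mu_i+\log|y_i|),\qquad F(t)=\log|\det S_v|-2\sum_{y\in S}\ell_y(t).
\]
Below, the implied constants may depend on $\varepsilon$. The functions $\ell_y$ are convex, and $F(0),F(1)\geq-O(1)$.

The monomials $y_iy_j$ span $U^*$. None of them vanishes on $U$, because the orbit of $\eta$ is irreducible and spans $W$. Compute the determinant in a basis of monomials containing a given $y_iy_j$. The weights of $U$ add up to zero, so
\[
F(t)\le O(1)+\max_{y\in S}\bigl(t\mu_i+\log|y_i|+t\mu_j+\log|y_j|-2\ell_y(t)\bigr)\le O(1).
\]
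By concavity $F$ is bounded. Hence $\ell_y(1/2)=(\ell_y(0)+\ell_y(1))/2+O(1)$ for every $y\in S$.

The displayed inequality at $t=1/2$ gives a $y$ for which both affine functions $t\mu_i+\log|y_i|$ and $t\mu_j+\log|y_j|$ are within $O(1)$ of $\ell_y$ at $1/2$. They lie below $\ell_y$, so they are within $O(1)$ of it at $0$ and at $1$. Thus $\mu_i-\mu_j=O(1)$. Since $\sum\mu_i=0$, the element $u'$ is bounded.
\end{proof}

We also need to know that, as $u$ varies, the numbers $\lambda(\tau,u)$ have few degrees of freedom. The proof uses the exchange argument for valuated matroids of Dress--Wenzel \cite{DW}. Put $\nu=e^2|\Sigma|+1$.

\begin{lemma}\label{lem:scales}
There are a constant $C_0\geq1$ and, for every finite $\sigma\subset\Delta$, a set $\cK(\sigma)\subset\R_{\geq0}$ with the following properties. Its cardinality is bounded in terms of $|\sigma|$, and $\cK(u\sigma)=\cK(\sigma)$ for $u\in\Delta$. For every $u\in\Delta$ and all non-empty $\tau_1,\dots,\tau_\nu\subseteq\sigma$ there are integers $a_i$, not all zero and with $|a_i|\le C_0$, such that $|\sum a_i\lambda(\tau_i,u)|$ is within $C_0$ of an element of $\cK(\sigma)$.
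\end{lemma}

\begin{proof}
Let $\phi$ be a linear form on $U\otimes K_v$ with no zero on $Y(\sigma)$. Choose a basis $B\subseteq Y(\sigma)$ minimizing $\prod_{b\in B}|\phi(b)|/|\det B|$. Write $y\in Y(\sigma)$ as $\sum c_bb$. Exchanging $b$ for $y$ shows that $|\phi(y)|\geq|c_b\phi(b)|$. Hence
\[
\log|\phi(y)|=\max_{b\in B}\bigl(\log|c_b|+\log|\phi(b)|\bigr)+O(1).
\]
On $Y(\sigma)$ the norm $\|u^{-1}y\|_v$ is, up to a factor $2$, the maximum of the absolute values of $e$ such forms. So there are $e^2|\Sigma|$ real parameters, depending on $u$, such that each $\log\|u^{-1}y\|_v$ equals one parameter plus some $\log|c_b|_v$, up to $O(1)$.

Now $\lambda(\tau_i,u)=\sum_{y\in S}\log\|u^{-1}y\|_v-\log|\det S|_v$ for some $v$ and some basis $S\subseteq Y(\sigma)$. Up to $O(1)$, this is a sum of $e$ parameters and a constant. The constant belongs to a list that depends only on the $\Delta$-orbit of $\sigma$, and whose length is bounded in terms of $|\sigma|$. Any $\nu$ such sums of parameters satisfy a non-trivial integer relation with bounded coefficients. We take for $\cK(\sigma)$ the absolute values of all the corresponding combinations of constants.
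\end{proof}

\section{Bounded cocycles on linear groups}\label{sec:cocycles}

We now carry the cocycles of Section \ref{sec:words} over to $\Delta$. Put
\[
D=2\,|\Sigma|\,|\cF|,\qquad n_0=3D+2\nu,\qquad Q=100\,\nu\, C_0 .
\]
Fix $n\geq n_0$ and a system of degree $n$ and size $C_n$ on $[0,m]$. The letter $C$ denotes constants which depend on $n$ and on the data of Section \ref{sec:linear}, but not on $m$ or on the system.

\subsection{Choice of the letters}

The letters will be
\[
g_{j,s}=b^s_{N_j}h_{j,s}\in\Lambda\qquad(1\le j\le m,\ s=\pm1),
\]
for suitable $h_{j,s}\in\Lambda$ and $N=(N_1,\dots,N_m)$. For $\varrho\in\cR$ and a word $\bs$, the \emph{nodes} of $(\varrho,\bs)$ are the elements
\[
x_j=\varrho(g_{1,s_1}\cdots g_{j,s_j})\in\Delta\qquad(0\le j\le m).
\]
The \emph{witnesses} of a finite set $\tau\subset\Delta$ are the vectors $xt_i\eta$ with $x\in\tau$, and the non-zero vectors $f(\bigwedge S)$ with $f\in\cF$ and $S\subseteq Y(\tau)$. Each is considered up to sign, and at each place of $\Sigma$. Their number is bounded in terms of $|\tau|$.

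Fix a non-principal ultrafilter on $\N$. A property holds for \emph{almost all} $N$ if it holds for almost all $N_1$, for almost all $N_2$, and so on, in this order. This defines an ultrafilter on $\N^m$, along which we take limits. For almost all $N$, the entry $N_j$ exceeds any prescribed function of $N_1,\dots,N_{j-1}$.

\begin{lemma}\label{lem:generic}
One can choose the $h_{j,s}$ and $\iota>0$ so that the following holds for almost all $N$. Let $\alpha=(\varrho,v,M)$ be a test, let $x_j$ be the nodes of some $(\varrho,\bs)$, and for non-zero $y\in M_\alpha$ put
\[
\psi_{j,s}(y)=|\phi_\alpha(h_{j,s}x_j^{-1}y)|\,/\,\|x_j^{-1}y\|.
\]
\begin{enumerate}
\item[(i)] If $y$ is a witness of $\{x_j,\dots,x_m\}$, then $\psi_{j,s_j}(y)\geq\iota$.
\item[(ii)] If $y$ is a witness of $\{x_0,\dots,x_m\}$, then $\psi_{j,-s_j}(y)\geq\iota$ for all $j$.
\item[(iii)] For every $y$, we have $\psi_{j,-s_j}(y)<\iota$ for fewer than $\dim M$ indices $j$.
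\end{enumerate}
\end{lemma}

\begin{proof}
Write $d=\dim M$. By Lemma \ref{lem:a}(i) and the irreducibility of $\Lambda$, for every $A$ there is a set $\cP\subset\Lambda$ of cardinality $A$ such that, for each test, any $d$ of the forms $\phi_\alpha\circ h$ with $h\in\cP$ are independent. Choose the $h_{j,s}$ independently and uniformly in $\cP$. We impose a number of conditions that does not depend on $A$, and show that each fails with probability $O(1/A)$.

In (i) and (ii), the vector $x_j^{-1}y$ does not depend on the element $h_{j,s}$ under consideration. Neither does its limit in projective space, which is killed by fewer than $d$ of the forms. So the limit of $\psi_{j,s}(y)$ is positive with probability at least $1-d/A$.

For (iii), fix the elements $h_{j,s_j}$ and indices $j_1<\dots<j_d$. Let $\cZ\subset M_\alpha^d$ be the set of limits of tuples of unit vectors proportional to $x_{j_1}^{-1}y,\dots,x_{j_d}^{-1}y$, where $y\neq0$ may depend on $N$. It is enough to show that, with probability $1-O(1/A)$, no $(y_1,\dots,y_d)\in\cZ$ satisfies $\phi_\alpha(h_{j_k,-s_{j_k}}y_k)=0$ for all $k$.

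We count zero patterns as R\'onyai--Babai--Ganapathy do \cite{RBG}. The \emph{pattern} of a point of $\cZ$ is the set of pairs $(k,h)$, with $h\in\cP$, such that $\phi_\alpha(hy_k)\ne0$. For each pattern $\Pi$ that occurs, let $F_\Pi$ be the product of the corresponding forms, with repetitions so that it has degree $A$ in each $y_k$. It is non-zero at a point exactly when the pattern of that point contains $\Pi$.

Evaluating the $F_\Pi$ at one point of each pattern thus gives an invertible triangular matrix. For almost all $N$ the approximating matrix is invertible too. Up to scaling its columns, the latter consists of values of homogeneous polynomials of degree $dA$ in $y\in M_\alpha$. So there are at most $\binom{dA+d-1}{d-1}=O(A^{d-1})$ patterns. Each of them excludes fewer than $d^d$ of the $A^d$ possible choices of the $h_{j_k,-s_{j_k}}$.
\end{proof}

Fix such elements $h_{j,s}$. By Proposition \ref{prop:contract}(b) there is $0<\beta<1$ such that $\dist(y,I^{s'}_\alpha)\le\beta$ implies $\dist(h_{j,s}y,R_\alpha)\geq\beta$, for all values of the indices.

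\subsection{Paths and thresholds}

An \emph{edge} of level $j\in[1,m]$ is a triple $(u,j,s)$ with $u\in\Delta$ and $s=\pm1$. Its tail is $u$ and its head is $u\rho(g_{j,s})$. A \emph{path} $w$ is a sequence of consecutive edges of levels $l+1,\dots,r$. We denote its nodes by $u_l,\dots,u_r$. The signs of its edges determine a cocycle $z_w=z_{l,r}(\bs;\cdot)$ on $[l,r]$. The group $\Delta$ acts freely on the set of paths, with finitely many orbits.

We use positive thresholds $\theta_0,\dots,\theta_{m-1}$ and $\delta_1,\dots,\delta_m$. Put
\[
\varepsilon_{j,k}=\theta_j^{\,3^k-3},\qquad\varepsilon_j=\varepsilon_{j,e},\qquad L_j=-\log\varepsilon_j.
\]

\begin{definition}
A non-empty finite set $\tau\subset\Delta$ is \emph{$j$-stable at $u$} if $\lambda(\tau,u)\le L_j$. A \emph{certificate} for this is a family of bases $S_v\subseteq Y(\tau)$ with $\vol_v(S_v,u)\geq\varepsilon_j$ for all $v\in\Sigma$.

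A non-zero vector $y\in M\otimes K_v$ is \emph{ahead} of the edge $(u,j,s)$ if $\dist(u^{-1}y,I^s_{\rho,v,M})\le\delta_j$.
\end{definition}

By Lemma \ref{lem:pin}, a given set is $j$-stable at only finitely many $u$. Put $\Phi_0=\{1\}$. For $j\geq1$ let $\Phi_j$ consist of $1$ and of all elements $x_j^{-1}u\rho(g_{j,s})$, where $x_0,\dots,x_j$ are nodes of some $(\varrho,\bs)$ and $\{x_0,\dots,x_j\}$ is $(j-1)$-stable at $u$. This is a finite set, which depends only on $N_1,\dots,N_j$ and $\theta_{j-1}$.

We make our choices in the order $\theta_0,\delta_1,N_1,\theta_1,\delta_2,N_2,\dots$. Thus $\theta_j$ and $\delta_{j+1}$ are functions of $N_1,\dots,N_j$, and at the end we take one $N$ in a set of the ultrafilter. We take $\theta_j$ small enough for the proof of Lemma \ref{lem:few}(i) below, and so that:
\begin{enumerate}
\item[(C1)] $L_0\geq Q$ and $L_j\geq QL_{j-1}$. For a basis $S$ of $U$, the values of $\log\vol_v(S,\cdot)$ at two nodes of a path, both of level at most $j$, differ by at most $L_j/2$.
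\item[(C2)] For the nodes of any $(\varrho,\bs)$ and $k\le j$, the set $\{x_k\}$ is $j$-stable at every point of $x_j\Phi_j$.
\end{enumerate}
We take $\delta_{j+1}\le\beta/4$ so small that:
\begin{enumerate}
\item[(C3)] If $u\in B(\varepsilon_j)\cup\Phi_j$, and both $\dist(y,I^s_{\rho,v,M})$ and $\dist(uy,I^{s'}_{\varrho,v,M})$ are at most $\delta_{j+1}$, then $(\varrho,u,s')=(\rho,1,s)$.
\item[(C4)] If, at some place, all vectors $xt_i\eta$ with $x\in\tau$ are ahead of an edge of level $j+1$, then $\tau$ is not $j$-stable at its tail.
\end{enumerate}
Condition (C3) can be met by Proposition \ref{prop:contract}(c) and compactness. For (C4), take a non-zero linear form vanishing on $I^s_{\rho,v,W}$. Its square is a non-zero form on $U$ which is small on all the normalized vectors involved, so all their determinants are small.

We also require:
\begin{enumerate}
\item[(C5)] If $\sigma\subseteq\{x_r,\dots,x_m\}$ for the nodes of some $(\varrho,\bs)$, where $r\geq1$, then $\cK(\sigma)$ contains no number between $L_0/4$ and $QL_{r-1}$.
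\end{enumerate}
To arrange this, note that $\cK(\sigma)$ is a list of bounded length of functions of $N_{r+1},\dots,N_m$. Each has a limit in $[0,\infty]$, which does not depend on the thresholds. Take $L_0/4$ larger than all the finite limits. Since $L_{r-1}$ depends only on $N_1,\dots,N_{r-1}$, condition (C5) then holds for almost all $N$.

Finally, each $N_j$ is taken large enough for Proposition \ref{prop:contract}(a) to give the implications
\begin{align}
\psi_{j,s}(y)\geq\iota&\ \Longrightarrow\ \dist(g_{j,s}x_j^{-1}y,I^s_\alpha)\le\delta_j,\label{eq:psi}\\
\dist(u^{-1}y,I^{s}_{\rho,v,M})\le\beta&\ \Longrightarrow\ y\text{ is ahead of every edge with head }u.\label{eq:nested}
\end{align}
We now fix an $N$ with all these properties and those of Lemma \ref{lem:generic}.

\subsection{Positions}

Let $w$ be a path with nodes $u_l,\dots,u_r$. By \eqref{eq:nested}, the edges of $w$ of which a vector $y$ is ahead form an initial segment. Their levels are $l+1,\dots,\pi_w(y)$ for some $\pi_w(y)\in[l,r]$. By (C1), a certificate of $j$-stability at $u_j$ is also a certificate of $i$-stability at $u_i$ for $j\le i<r$.

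We attach a position $p_w(\tau)\in[l,r]$ to each non-empty finite set $\tau\subset\Delta$. Call $\tau$ \emph{$w$-stable} if it is $(r-1)$-stable at $u_{r-1}$.
\begin{itemize}
\item If $\tau$ is $w$-stable, $p_w(\tau)$ is the least $j\geq l$ such that $\tau$ is $j$-stable at $u_j$.
\item Otherwise, as $\omega_{v,1}=\varepsilon_{r-1,1}=1$, we can choose $v\in\Sigma$, $0<k<e$ and $S\subseteq Y(\tau)$ of cardinality $k$ with
\[
\vol_v(S,u_{r-1})\geq\varepsilon_{r-1,k},\qquad\omega_{v,k+1}(\tau,u_{r-1})<\varepsilon_{r-1,k+1}.
\]
Choose $f\in\cF$ whose value on a unit vector proportional to $\bigwedge u_{r-1}^{-1}S$ has maximal norm. Put $p_w(\tau)=\pi_w(f(\bigwedge S))$.
\end{itemize}
By Lemma \ref{lem:covariants} and compactness, this maximal norm is bounded below by a positive constant. We make all choices $\Delta$-equivariantly. Note that a $w$-stable set never has position $r$.

\begin{lemma}\label{lem:few}
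\begin{enumerate}
\item[(i)] In a family of sets totally ordered by inclusion, those which are not $w$-stable have at most $D$ distinct positions.
\item[(ii)] If the $w$-stable subsets of $\sigma$ have at least $2\nu$ distinct positions, then for one of these positions $j>l$ the set $\cK(\sigma)$ contains a number between $L_{j-1}/4$ and $QL_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau\subseteq\tau'$ have the same $v$ and $f$, and hence the same $k$. Let $S,S'$ be the chosen sets, and translate so that $u_{r-1}=1$. The vectors of $S$ are at distance $O(\varepsilon_{r-1,k+1}/\varepsilon_{r-1,k})$ from the span of $S'$. So the lines of $\bigwedge S$ and $\bigwedge S'$ are at distance
\[
O(\varepsilon_{r-1,k+1}/\varepsilon_{r-1,k}^2)=O(\theta_{r-1}).
\]
The same holds for their images $y,y'$ under $f$. If $\theta_{r-1}$ is small in terms of the letters of level less than $r$, then these lines remain as close as we wish after translation by any of $u_l^{-1},\dots,u_{r-1}^{-1}$. By \eqref{eq:nested}, if one of $y,y'$ is ahead of an edge of $w$ then the other is ahead of the preceding edge. Thus $|\pi_w(y)-\pi_w(y')|\le1$, and each pair $(v,f)$ gives at most two positions.

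(ii) If $\tau$ is $w$-stable with position $j>l$, then (C1) gives
\[
L_{j-1}/2\le\lambda(\tau,u_l)\le2L_j.
\]
Choose $\nu$ such subsets whose positions differ pairwise by at least $2$, and apply Lemma \ref{lem:scales} with $u=u_l$. Let $j$ be the largest position that has a non-zero coefficient. The other terms add up to at most $2\nu C_0L_{j-1}/Q=L_{j-1}/50$ in absolute value. Since $C_0\le L_0/100$, the claim follows.
\end{proof}

\subsection{The uniform bound}

The next proposition allows us to sum over all paths with a bound independent of $m$.

\begin{proposition}\label{prop:bound}
Let $\sigma\subset\Delta$ have at most $n+1$ elements. Let $\tau_0,\dots,\tau_n$ be non-empty subsets of $\sigma$ which can be divided into three families, each totally ordered by inclusion. Then the sum
\[
\sum_w\bigl|z_w(p_w(\tau_0),\dots,p_w(\tau_n))\bigr|
\]
has finitely many non-zero terms, and is at most $C$.
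\end{proposition}

\begin{proof}
Call $w$ \emph{active} if its term is non-zero. Then the $n+1$ positions are distinct and include $l$ and $r$. We first show that the active paths are all contained in at most $C$ paths.

The position $r$ comes from a set which is not $w$-stable. So some witness $y^+$ of $\sigma$ is ahead of every edge of $w$. By Lemma \ref{lem:few}(i), at least $n+1-3D\geq2\nu$ of the positions come from $w$-stable sets. By Lemma \ref{lem:few}(ii), $\sigma$ is $j$-stable at $u_j$ for some $l<j<r$ such that $\cK(\sigma)$ contains a number between $L_{j-1}/4$ and $QL_j$. By (C1), at most $3|\cK(\sigma)|$ integers $j$ have this last property.

There are thus at most $C$ choices for $y^+$, for $j$ and for a certificate at $u_j$. We fix them. Lemma \ref{lem:pin} and (C3) give the following uniqueness statement.
\begin{enumerate}
\item[$(*)$] Suppose that $y^+$ is ahead of two edges of level $i+1$. If their tails are equal, or share a certificate of $i$-stability, then the edges are equal.
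\end{enumerate}
It follows that the edge of level $j+1$ of $w$ is determined, and then so are its later edges, one after another. For the earlier edges we look at the set whose position is $l$.

Suppose first that this set is $w$-stable, and fix its certificate at $u_l$. Let $w,w'$ be two active paths with the same data, starting at $l\le l'$. The certificate remains valid at the node of level $l'$ of $w$. By $(*)$ the two paths agree from level $l'$ on, for as long as both continue. So all such paths lie on a single path.

Suppose instead that the set is not $w$-stable. Then some witness $y^-\in M\otimes K_v$ of $\sigma$ is ahead of no edge of $w$, and we fix $y^-$. Consider the paths which end at $u_j$, at level $j$, and contain no edge of which $y^-$ is ahead. Read backwards, they form a rooted tree in which each vertex has at most two children. Every path is a translate of a segment of the nodes of some $(\rho,\bs)$. Hence, by Lemma \ref{lem:generic}(iii) and \eqref{eq:psi}, each branch of this tree passes through fewer than $\dim M$ vertices with two children. So the tree has at most $2^{\dim M}$ leaves. This proves the assertion on active paths.

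Finally, let $w$ run over the subpaths of a fixed path $\bar w$. Then $p_w(\tau_i)=\cl_{l,r}(k_i)$, where $k_i$ is either $p_{\bar w}(\tau_i)$ or $\pi_{\bar w}(y)$ for a witness $y$ of $\sigma$. There are at most $C$ such tuples $(k_0,\dots,k_n)$. By \eqref{eq:size}, each of them contributes at most $C_n$.
\end{proof}

\begin{definition}
The cocycle on $\Delta$ attached to the system is
\[
Z=\sum_wp_w^\sharp z_w .
\]
\end{definition}

It is $\Delta$-invariant, and $\|Z\|_\infty\le C$ by Proposition \ref{prop:bound}. Moreover $Z=\dd\Theta$, where
\[
\Theta=\sum_wp_w^\sharp\bigl(z_w(r,\cdot)\bigr).
\]
Indeed, if the term of index $w$ is non-zero on a tuple, then some chain of subsets has $n>D$ distinct positions. So the tuple is $w$-stable. By Lemma \ref{lem:pin}, the number of such $w$ is bounded independently of the tuple. Thus $\Theta\in C^{n-1}_b(\Delta)$, with a bound that depends on all our choices.

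\subsection{Evaluation on word chains}

For $\varrho\in\cR$ put
\[
Z_\varrho(\bs;k_0,\dots,k_n)=Z(x_{k_0},\dots,x_{k_n}),
\]
where the $x_k$ are the nodes of $(\varrho,\bs)$. We must check that unrelated paths do not cancel the contribution of the path given by $\bs$.

\begin{proposition}\label{prop:eval}
For every word chain $c$ of degree $n$,
\[
|\langle Z_\rho,c\rangle-\langle z,c\rangle|\le C\|\partial c\|,\qquad
|\langle Z_\varrho,c\rangle|\le C\|\partial c\|\quad(\varrho\neq\rho).
\]
\end{proposition}

\begin{proof}
Fix $(\varrho,\bs)$. For $\tau\subseteq[0,m]$, write $p_w(\tau)$ for the position of the corresponding set of nodes, and define stability in the same way. Given a path $w$ ending at level $r$, call $\tau$ \emph{low} if $\tau\subseteq[0,r-1]$ and \emph{high} if $\tau\subseteq[r,m]$. Put
\[
q_w(\tau)=\begin{cases}p_w(\tau)&\text{if $\tau$ is high,}\\ p_w(\tau\cap[0,r-1])&\text{otherwise,}\end{cases}
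\qquad Z'(\bs;\cdot)=\sum_wq_w^\sharp z_w.
\]
Each term of \eqref{eq:prism} involves at most three totally ordered families of sets. So Proposition \ref{prop:bound} gives $Z'-Z_\varrho=\dd P$ with $|P|\le C$. The function $P$ is local, by $\Delta$-equivariance. It therefore suffices to prove that $Z'=z$ if $\varrho=\rho$, and that $Z'=0$ otherwise.

Suppose that $q_w^\sharp z_w\ne0$. Then $q_w$ takes $n+1$ distinct values, including $l$ and $r$, on some increasing chain of sets. These values are the positions of a chain of high sets and of a chain of low sets. At most $2D$ of them come from sets which are not $w$-stable. Fewer than $2\nu$ come from $w$-stable high sets, by Lemma \ref{lem:few}(ii) and (C5). Hence at least two come from $w$-stable low sets.

It follows that $\{x_0,\dots,x_{r-1}\}$ is $(r-2)$-stable at $u_{r-2}$. In other words,
\[
x_{r-1}^{-1}u_{r-1}\in\Phi_{r-1}.
\]
By (C2), every low set is $w$-stable. The value $r$ must therefore come from a witness $y$ of a high set which is ahead of the last edge $(u_{r-1},r,s)$ of $w$. On the other hand, Lemma \ref{lem:generic}(i) and \eqref{eq:psi} give
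\[
\dist(x_{r-1}^{-1}y,I^{s_r}_{\varrho,v,M})\le\delta_r.
\]
Condition (C3) now shows that $\varrho=\rho$, $u_{r-1}=x_{r-1}$ and $s=s_r$. This settles the case $\varrho\ne\rho$.

Let $\varrho=\rho$, let $\bar w$ be the path with nodes $x_0,\dots,x_m$, and consider any $w$ whose last edge belongs to $\bar w$. By Lemma \ref{lem:generic}(i), all witnesses of a high set are ahead of this edge. By (C4), a high set is not $w$-stable, and its position is $r$. By (C2), every low set is $w$-stable.

If $w$ is not contained in $\bar w$, it contains an edge of some level $j$ with head $x_j$ and sign $-s_j$. By Lemma \ref{lem:generic}(ii), all vectors $x_kt_i\eta$ are ahead of this edge, and so of the first edge of $w$. By (C4) no set has position $l$. Thus $q_w^\sharp z_w=0$.

If $w$ is contained in $\bar w$, a low set $\tau$ is $j$-stable at $x_j$ if and only if $\min\tau\le j$. One direction is (C2). The other follows from Lemma \ref{lem:generic}(i) and (C4). Hence $q_w(\tau)=\cl_{l,r}(\min\tau)$ for every $\tau$, and $q_w^\sharp z_w=\cl_{l,r}^*z_{l,r}(\bs;\cdot)$. Summing over $l<r$ gives $Z'=z$.
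\end{proof}

The last step is the duality between closed range and the uniform boundary condition, due to Matsumoto--Morita \cite{MM}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\geq n_0$ and $T>0$. Take $z$ and $c$ from Proposition \ref{prop:words}, and construct $\Theta$ as above. Replace each position $k$ by $g_{1,s_1}\cdots g_{k,s_k}\in\Lambda$ and average over $\bs$. This turns $c$ into a finite chain $\tilde c$ on $\Gamma$. The orbit of a tuple depends only on the letters between its extreme positions, so $\|\partial\tilde c\|_1\le\|\partial c\|$.

Define $\varpi\colon\Gamma\to\Delta$ by $\varpi(\lambda\gamma)=\rho(\lambda)$, where $\lambda\in\Lambda$ and $\gamma$ runs over our coset representatives. The transfer
\[
\tilde\Theta(x_0,\dots,x_{n-1})=\sum_\gamma\Theta\bigl(\varpi(\gamma x_0),\dots,\varpi(\gamma x_{n-1})\bigr)
\]
belongs to $C_b^{n-1}(\Gamma)$ and satisfies $\|\dd\tilde\Theta\|_\infty\le C$. Its restriction to $\Lambda$ is $\sum_\gamma\rho_\gamma^*\Theta$. At least one $\rho_\gamma$ equals $\rho$, so Proposition \ref{prop:eval} gives
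\[
\dd\tilde\Theta(\tilde c)\geq\langle z,c\rangle-C\|\partial c\|>(T-C)\|\partial c\|.
\]

Suppose that $\dd\colon C_b^{n-1}(\Gamma)\to C_b^n(\Gamma)$ has closed image. By the open mapping theorem, $\dd\tilde\Theta$ then has a primitive of norm at most $C'$, with $C'$ independent of $T$. This gives $\dd\tilde\Theta(\tilde c)\le C'\|\partial c\|$, a contradiction for large $T$.

So the image is not closed. The image of a bounded operator between Banach spaces is closed whenever it has finite codimension. Hence our image has infinite codimension in its closure, and the quotient is the space of classes of seminorm zero.
\end{proof}

\section{Appendix: Comparison with the construction on a tree}

Consider the graph with vertices $0,\dots,m$ and two edges, labelled $\pm1$, directed from $j-1$ to $j$ for each $j$. Its fundamental group is free and acts freely on the universal covering tree. The paths of Section \ref{sec:cocycles} correspond to the directed segments $w$ of this tree. In place of $p_w$ we may use the nearest point projection $\pi_w$ onto $w$, and form
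\[
Z=\sum_w\pi_w^*z_w,\qquad\Theta=\sum_w\pi_w^*\bigl(z_w(r,\cdot)\bigr).
\]

Suppose that $\pi_w^*z_w$ is non-zero on a tuple. Then $w$ lies on the geodesic between two of its entries, and contains in its interior the projection of a third. So $w$ is contained in one of at most $(n+1)^3$ directed segments, and \eqref{eq:size} gives $\|Z\|_\infty\le(n+1)^3C_n$. This is the analogue of Proposition \ref{prop:bound}. The analogue of Proposition \ref{prop:eval} is the identity $Z=z$ on directed segments.

For $n=2$, the cochain $\Theta$ is at bounded distance from a combination of the counting quasimorphisms of \cite{Br}, for words of length two. For $n\geq3$ it is bounded, but no primitive of $Z$ is bounded uniformly in $T$. For $n=3$ this is the failure of closed range first observed by Soma \cite{So}.

In higher rank the counting argument above breaks down, because a flat through two entries of a tuple may contain arbitrarily many parallel translates of $w$. Stability, together with Lemmas \ref{lem:pin} and \ref{lem:scales}, takes the place of the branch point in the tree.

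\end{document}
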